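# Homological mirror symmetry of tori requires idempotent completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the standard symplectic torus of dimension $2n\ge 6$ and let $\check M$ be its SYZ dual, the $n$-th power of the Tate curve. Homological mirror symmetry for this pair is known after formal direct summands are added to the Fukaya category. We show that this step cannot be avoided by admitting more smooth Lagrangians. The classes of all unobstructed immersed Lagrangians with rank one local systems span a subgroup of infinite corank in $K_0(\check M)$. For $n=3$ this remains true if we add all unitary local systems, and all local systems on Lagrangians without a hyperbolic piece. Hence the twisted complexes of these Lagrangians do not form the derived category of any variety, and they carry no Bridgeland stability condition. The obstruction is a dilogarithm, which appears as the constant term of an Abel–Jacobi invariant.

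## 1. Introduction

In this paper, we show that homological mirror symmetry without idempotent completion fails for the simplest Calabi–Yau manifolds of dimension at least three.

Let $M\to B$ and $\check M\to B$ be dual torus fibrations [SYZ]. Lagrangian sections of $M$ correspond to line bundles on $\check M$ [LYZ], and multi-sections are expected to account for vector bundles. Kontsevich and Soibelman [KS] made this into an approach to Kontsevich's conjecture [Ko]
$$\mathit{Tr}(Fuk(M))\simeq D^b(coh(\check M)),\tag{1.1}$$
where $\mathit{Tr}$ denotes the triangulated category of twisted complexes. Futaki and Kajiura [FK] adapted the approach to toric manifolds. For projective spaces and their products they proved an equivalence of exactly this form, with Morse homotopy in place of $Fuk$. Sections suffice there, as line bundles generate $K_0$. Multi-sections are studied in that framework in [NS].

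For compact Calabi–Yau manifolds one usually replaces the left side of (1.1) by its idempotent completion, as Abouzaid and Smith do for tori [AS]. The added objects are formal summands with no given geometric meaning. Joyce conjectured that they are unnecessary once immersed and certain singular Lagrangians with rank one local systems are admitted [Jo, Conjecture 3.6]; see also [Li]. This is a precondition for the Thomas–Yau program, since only an idempotent complete category can carry a Bridgeland stability condition.

We take $M=\mathbb R^{2n}/\mathbb Z^{2n}$ with $n\ge3$ and work over the Novikov field. Our $Fuk(M)$ contains all immersed Lagrangians with bounding cochains and rank one local systems. For $n=3$ it also contains unitary local systems of every rank, and arbitrary local systems on Lagrangians with no hyperbolic piece. We prove (Theorem 5.1) that the mirror functor satisfies
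$$\operatorname{rank}\ \operatorname{coker}\bigl(K_0(\mathit{Tr}(Fuk(M)))\to K_0(\check M)\bigr)=\infty .$$
It follows that (1.1) holds for no variety $\check M$ at all, and that $\mathit{Tr}(Fuk(M))$ has no stability condition. Some vector bundles are mirror to no multi-section. Joyce's conjecture can hold for $M$ only if the singular Lagrangians supply infinitely many new independent classes in $K_0$.

The idea is as follows. Modulo a small power of the Novikov parameter, the Floer module of a Lagrangian $L$ sees neither the bounding cochain nor long paths in $L$. An isogeny turns this small power into an arbitrarily large one. Deforming the local system on $L$ then deforms the mirror object through almost holomorphic vector bundles, along which the holomorphic Chern–Simons functional is almost constant. This constrains Abel–Jacobi invariants, and explicit curves of genus three violate the constraint.

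Kapustin and Orlov [KO] argued that Lagrangians miss some cohomological charges for special values of the Kähler parameters. Our obstruction lives at the large volume limit and is invisible in cohomology. Collino [Col] found that limits of Ceresa cycles are regulators of $K_3$; see also [GGK, Go]. Curves like ours appear in [BST], and the last step of our proof follows an idea of Nori [No]. Corradini [Cor] realizes tropical Ceresa cycles by Lagrangians. A link between Abel–Jacobi invariants and Chern–Simons invariants of mirror Lagrangians is expected from physics [Wi, Wa] and is studied for the quintic in [Ha]. Volodin's space plays a related role in higher torsion [Ig].

In section 2 we recall the dual fibrations and state what we use about $Fuk(M)$. In section 3 we construct the curves and compute their invariants. In section 4 we derive the constraint satisfied by Lagrangians. In the last section we compare the two.

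## 2. Dual torus fibrations and the Fukaya category

### 2.1. Dual torus fibrations

Fix $n\ge3$. Let $B=\mathbb R^n/\mathbb Z^n$ and $M=B\times\mathbb R^n/\mathbb Z^n$, with coordinates $(x,y)$, symplectic form $\sum dx_i\wedge dy_i$ and the standard complex structure $J$. Let
$$\Lambda=\Bigl\{\sum c_iT^{a_i}\ \Big|\ c_i\in\mathbb C,\ a_i\in\mathbb R,\ a_i\to\infty\Bigr\},$$
with valuation $\mathrm{val}$ and valuation ring $\Lambda_0$. The dual fibration is $\check M=E^n$, where $E=\Lambda^\times/T^{\mathbb Z}$ is the Tate curve. We put $Y=E^3\times\{1\}^{n-3}\subset\check M$ and embed it in $(\mathbb P^2)^3\subset\mathbb P^{26}$, with homogeneous coordinates $X_i$.

The group $\mathrm{Aut}(\mathbb C)$ acts on $\Lambda$ through the coefficients, and a bar denotes complex conjugation. The equation of $E$ has coefficients that are convergent series in $\mathbb Z[[T]]$. So $\mathrm{Aut}(\mathbb C)$ acts on sheaves and cycles on $\check M$ and $Y$.

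Let $\mathbb F\subset\Lambda$ be the dense subfield of series that converge absolutely for small $T=t>0$. It is henselian by the contraction principle, its value group is $\mathbb R$, and its residue field is $\mathbb C$. Hence it is algebraically closed. Algebraic data on $Y$ over $\mathbb F$ specialize, for small $t$, to
$$Y_t=(\mathbb C^\times/t^{\mathbb Z})^3 .$$
We write $\tau=-\log t$. On $Y_t$ we use the logarithmic coordinates $w_k=x_k+\sqrt{-1}\,\theta_k$ and the form $\Omega=dw_1\wedge dw_2\wedge dw_3$. All asymptotic statements refer to $t\to0$.

### 2.2. The Fukaya category $Fuk(M)$

**Objects.** A *brane* $\mathbf L$ consists of

- a closed graded spin Lagrangian immersion $L\to M$ with transverse double points, possibly disconnected;
- a local system of free $\Lambda_0$-modules of finite rank on $L$;
- a bounding cochain $b$ with $\mathrm{val}(b)>0$.

We write $\rho$ for the complex local system obtained by reducing modulo the maximal ideal. The brane is *admissible* if one of the following holds on each component of $L$:

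(a) $\rho$ has rank one;

(b) $n=3$ and $\rho$ is unitary;

(c) $n=3$ and the component has zero simplicial volume, that is, no hyperbolic piece.

The objects of $Fuk(M)$ are the admissible branes.

**Properties of the construction.** We take as given the Floer theory of [FOOO, AJ] in the form of [Fu2], with gradings and local systems as in [Jo, §2]. We use the following features of it.

**(F1)** A finite transverse family of branes forms a strictly unital filtered $A_\infty$-category over $\Lambda_0$. Up to unital filtered homotopy equivalence, it is independent of auxiliary choices and compatible with subfamilies. Over $\Lambda$, a Hamiltonian diffeomorphism carries a brane to an isomorphic one.

**(F2)** Before bounding cochains are inserted, the structure maps are sums over classes of possibly broken $J$-holomorphic polygons. A class of area $\alpha$ contributes $T^\alpha$ times a real operation, twisted by parallel transport along the boundary. The same holds for the equivalences that compare auxiliary choices for the fixed $J$.

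The category $Fuk(M)$ is assembled from these families over $\Lambda$. Each argument below involves finitely many branes.

### 2.3. Lagrangian sections and line bundles

For $d\in\mathbb Z$, let $S_d$ be the section $y=dx$ with the trivial local system. It bounds no discs, and we use the canonical model $CF(S_d,S_d)=H^*(S_d;\Lambda_0)$. The complex $CF(S_d,S_{d'})$ lies in degree $0$ if $d<d'$ and in degree $n$ if $d>d'$.

Let $N_d$ be the line bundle on $\check M$ whose sections satisfy
$$\theta(z)=T^{d|\gamma|^2/2}z^{d\gamma}\,\theta(T^\gamma z),\qquad\gamma\in\mathbb Z^n .$$
We use the known mirror symmetry for these objects [PZ, KS, Fu1, AS, Ab]. *Over $\Lambda$, the category of the $S_d$ is quasi-isomorphic to the DG category of the $N_d$. For $d>0$, the point of $S_{d'}\cap S_{d'+d}$ over $x\in B$ corresponds to*
$$\theta_x=\sum_{m\in\mathbb Z^n,\ m/d\equiv x}T^{|m|^2/2d}z^m .\tag{2.1}$$

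The $N_d$ split-generate $D^b(coh(\check M))$, and $\check M$ is smooth and proper. So each module $CF(-,\mathbf L)$ over the sections is represented by a bounded complex of coherent sheaves. This defines the exact *mirror functor*
$$\Phi:\mathit{Tr}(Fuk(M))\to D^b(coh(\check M)),\qquad R\mathrm{Hom}(N_d,\Phi(\mathbf L))\simeq CF(S_d,\mathbf L)\otimes\Lambda .$$
It is fully faithful on twisted complexes of the $S_d$.

For $D\ge1$, let $\pi_D:(\Lambda^\times/T^{D\mathbb Z})^n\to\check M$ be the isogeny $z\mapsto z$, and put
$$\psi_D\mathcal E=\pi_{D*}(\mathcal E|_{T\to T^D}).$$
This operation is defined over $\mathbb F$ and commutes with $\mathrm{Aut}(\mathbb C)$.

**Lemma 2.1.** *Let $\mathcal A$ be the filtered category of finitely many sections $S_{d_j}$, and $\mathcal A_D$ that of the $S_{Dd_j}$. There is a unital $A_\infty$-functor $\mathcal A\to\mathcal A_D|_{T\to T^D}$ over $\Lambda_0$ which corresponds to $\pi_D^*$ on morphisms of degree zero.*

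*Proof.* Under the covering $(x,y)\mapsto(Dx,y)$ of $M$, the preimage of $S_d$ is $S_{Dd}$. Polygons lift, and lifting divides area by $D$. If we pull back the auxiliary data, pull-back of cochains is therefore a strict functor. It sends an intersection point to the sum of its preimages, which is $\pi_D^*$ by (2.1). For other data, compose with the equivalence of (F1). Its linear term fixes the intersection points, since two sections bound no nonconstant strip. ∎

## 3. Curves in $Y$ and their Abel–Jacobi invariants

In the first subsection we define the invariant. In the other two we construct curves and evaluate it on them.

### 3.1. Negligible classes

The Abel–Jacobi invariant of a homologically trivial $1$-cycle on $Y_t$ lies in $(F^2H^3(Y_t))^*/H_3(Y_t,\mathbb Z)$. We call $\xi\in K_0(Y_{\mathbb F})$ *negligible* if, for some $N\ge1$,

- the cycle class $2N\,ch_2(\xi)=N(c_1^2-2c_2)(\xi)$ is homologically trivial, and
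- its Abel–Jacobi invariant has a lift $\nu_t\in(F^2H^3(Y_t))^*$, continuous in $t$, with $\nu_t(\Omega)\to0$.

Negligible classes form a subgroup.

If a function of $t$ equals $P(\tau)+o(1)$ for a polynomial $P$, we call $P(0)$ its *constant term*. Two continuous lifts differ by a fixed class in $H_3$, and the periods of $\mathrm{Re}\,\Omega$ lie in $\mathbb Z\tau^3+4\pi^2\mathbb Z\tau$. Thus, for a negligible class, $\mathrm{Re}\,\nu_t(\Omega)$ has constant term zero for *every* continuous lift.

### 3.2. Curves of genus three

Let $\mathcal R$ be the set of $\lambda\in\mathbb C$ such that
$$\zeta=(1-\lambda)(1-\lambda^{-1})$$
is a root of unity of odd prime order $p=p_\lambda$. It is stable under $\mathrm{Aut}(\mathbb C)$ and contains no real number. Below, $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$.

Put $\alpha=(0,1,A)$, $\beta=(0,1,A')$ and $Q_k=(u-\alpha_k)(1-s\beta_ku)$. The equations
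$$y_k^2=Q_iQ_j,\qquad y_1y_2y_3=Q_1Q_2Q_3$$
define a $(\mathbb Z/2)^2$-cover of the $u$-line. It maps to each of the three elliptic curves $y_k^2=Q_iQ_j$. We choose $s,A,A'$ so that these are isogenous to $E$.

The quotient of $\mathbb C^\times/\kappa^{2\mathbb Z}$ by $z\mapsto z^{-1}$ has the coordinate
$$\sum_{m\text{ odd}}\kappa^{(m^2-1)/2}z^m\Big/\sum_{m\text{ even}}\kappa^{m^2/2}z^m .$$
Its branch values at $z=\pm1$ and $z=\pm\kappa$ are $a_\pm\sim\pm2$ and $b_\pm\sim\pm(2\kappa)^{-1}$. Their cross-ratio
$$\mu(\kappa)=\frac{(a_+-a_-)(b_--b_+)}{(a_+-b_+)(a_--b_-)}=16\kappa+O(\kappa^2)$$
is a convergent series with rational coefficients. Now set $\kappa=T^{1/2p}$ and $(\kappa_1,\kappa_2,\kappa_3)=(\zeta\kappa,\kappa,\kappa)$. We equate cross-ratios:
$$\frac{s(\alpha_i-\alpha_j)(\beta_i-\beta_j)}{(1-s\alpha_i\beta_i)(1-s\alpha_j\beta_j)}=\mu(\kappa_k),\qquad k=1,2,3.\tag{3.1}$$

Write $s=16\kappa s_1$ and divide by $16\kappa$. At $\kappa=0$ the equations become
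$$s_1=1,\qquad AA'=1,\qquad(1-A)(1-A')=\zeta,$$
and their Jacobian is $\pm(A-A')$. So (3.1) has a unique formal solution with $(A,A')=(\lambda,\lambda^{-1})$ at $\kappa=0$, and this solution converges. Let $C_\lambda$ be the resulting smooth projective curve over $\mathbb F$.

By (3.1), the curve $y_k^2=Q_iQ_j$ is isomorphic to the Tate curve with parameter $\kappa_k^2$. We choose the isomorphism $z_k$ so that $z_k=1$ at $u=\alpha_i$, which fixes it up to inversion. Write $d\log z_k=c_k\,du/y_k$. The circle $|z_k|=1$ lies over a bounded arc from $\alpha_i$ to $\alpha_j$, so it is homotopic to a lift of a large fixed circle $|u|=\text{const}$. Integrating over it shows that $c_k$ is a power series in $\kappa$ with $c_k(0)=\pm1$. We choose the sign $+$ and define
$$\varphi_\lambda=(z_1^p,z_2^p,z_3^p):C_\lambda\to Y .$$
This makes sense because $\kappa_k^{2p}=T$. Since the formal solution and the normalizations are unique,
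$$\sigma(C_\lambda,\varphi_\lambda)=(C_{\sigma\lambda},\varphi_{\sigma\lambda})\qquad\text{for all }\sigma\in\mathrm{Aut}(\mathbb C).\tag{3.2}$$

We next describe $C_\lambda$ for small $t$. The substitution $u'=1/(su)$, $y_k'=u'y_k/u$ exchanges $\alpha$ and $\beta$ in the equations, and
$$du/y_k=-du'/y_k' .\tag{3.3}$$
It interchanges the two *halves* $|u|\le|s|^{-1/2}$ and $|u'|\le|s|^{-1/2}$.

The part where both $|u|$ and $|u'|$ are large consists of four *necks*. They are labelled by the $\epsilon\in\{\pm1\}^3$ with $\epsilon_1\epsilon_2\epsilon_3=1$, and on them
$$y_k=\epsilon_k\,u\prod_{l=i,j}(1-\alpha_l/u)^{1/2}(1-\beta_l/u')^{1/2}.$$
Integrating $dw_k=p\,c_k\,du/y_k$ gives
$$w=p\,\epsilon\log u+c_\epsilon+O(|u|^{-1}+|u'|^{-1}),\tag{3.4}$$
where $c_\epsilon$ is independent of $t$ and the error is holomorphic. Along a neck, $x=\mathrm{Re}\,w$ moves from $O(1)$ to $\epsilon\tau/2+O(1)$.

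### 3.3. The constant term

For nonreal $\lambda$ put
$$W(\lambda)=\int_{\mathbb C}\log|r-\lambda|\;d\log|r-1|\wedge d\log|r|=\int_{\mathrm{Im}\,r>0}\log\frac{|\bar r-\lambda|}{|r-\lambda|}\,\frac{\mathrm{Im}\,r}{|r|^2|r-1|^2}\,d\mathrm{Area}.$$
This is $\pi$ times the Bloch–Wigner dilogarithm. The second expression shows that $W(\lambda)$ has the sign of $\mathrm{Im}\,\lambda$. So $v(\lambda)=W(\lambda)-W(\lambda^{-1})$ satisfies
$$v(\lambda)\ne0,\qquad v(\lambda^{-1})=v(\bar\lambda)=-v(\lambda).\tag{3.5}$$

**Lemma 3.1.** *Let $Z=\sum n_\lambda\,\varphi_{\lambda*}[C_\lambda]$ be homologically trivial. Choose a chain bounding $Z_{t_0}$, and let $\Gamma_t$ be its sum with the chain swept out by $Z$ from $t_0$ to $t$. Then $\mathrm{Re}\int_{\Gamma_t}\Omega$ has constant term $8\sum n_\lambda\,p_\lambda^3\,v(\lambda)$.*

*Proof.* We use the identity
$$\mathrm{Re}\,\Omega=\sum_{(i,j,k)}dx_i\wedge\mathrm{Re}(dw_j\wedge dw_k)-2\,dx_1\wedge dx_2\wedge dx_3 .$$
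Below, $\delta$ is a small positive constant.

The closed form $dw_2\wedge dw_3$ vanishes on $Z_t$. So its integral $I(t)$ over the slice $\Gamma_t\cap\{x_1=c\}$ does not depend on $c$, and
$$\int_{\Gamma_t}dx_1\wedge dw_2\wedge dw_3=\tau I(t).$$
Take $c=\tau/4$. By (3.4), the boundary of the slice consists of loops that are $O(t^\delta)$-close in $C^1$ to straight circles
$$\theta\mapsto\epsilon\tau/4+\text{const}+\sqrt{-1}\,p\,\theta\,\epsilon .$$
Translate these circles to the origin along straight segments. The cylinders swept out have integrals that are affine in $\tau$. The translated circles are homologous to zero in total, so they bound a fixed chain in the torus $\{x=0\}$. These chains close up the slice to a $2$-cycle, whose class is independent of $t$ by continuity. Hence $I(t)$ is a polynomial in $\tau$ plus $O(t^\delta)$, and $\tau I(t)$ has constant term zero. The other two terms of the sum are treated in the same way.

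It remains to integrate $dx_1\wedge dx_2\wedge dx_3$, which is pulled back from $(\mathbb R/\tau\mathbb Z)^3$. Cut each $C_\lambda$ into its halves. The cuts project to loops of length $O(t^\delta)$. Capping these loops turns each projected half into a closed surface that lifts to $\mathbb R^3$. Up to a fixed multiple of $\tau^3$, our integral is the sum of the signed volumes $\int x_1\,dx_2\wedge dx_3$ enclosed by these surfaces.

On the necks of the first half, (3.4) bounds this integrand by a constant times $|u|^{-1}\log|u|\;d\log|u|\,d\arg u$. So the volume converges to the corresponding integral over the curve at $\kappa=0$.

That curve is the conic with homogeneous coordinates $v_k=\sqrt{u-\alpha_k}$, where $y_k=v_iv_j$. Projection from $(1:1:1)$ gives the coordinate $r=(v_1-v_3)/(v_1-v_2)$. The four punctures
$$\epsilon=(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1)$$
lie at $r=\lambda,1,0,\infty$ respectively, and $dw$ has residue $-p\epsilon$ there. Thus, up to translation,
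$$x=p\begin{pmatrix}-1&-1&1\\-1&1&-1\\-1&1&1\end{pmatrix}\begin{pmatrix}\log|r-\lambda|\\ \log|r-1|\\ \log|r|\end{pmatrix}.$$
The matrix has determinant $-4$, so the limiting volume is $-4p^3W(\lambda)$.

By (3.3), the second half is obtained by replacing $\lambda$ with $\lambda^{-1}$ and $x$ with $-x$. It contributes $4p^3W(\lambda^{-1})$. Multiplying the total by $-2$ gives the result. ∎

## 4. Lagrangian branes and almost holomorphic vector bundles

In this section we prove the following constraint on the image of $\Phi$. The first three subsections prepare for the proof, which is given in subsection 4.4.

**Proposition 4.1.** *Let $\sigma\in\mathrm{Aut}(\mathbb C)$. Suppose that the image of $\xi\in K_0(\check M_{\mathbb F})$ in $K_0(\check M)$ is an integer combination of classes*
$$[\sigma\Phi(\mathbf L)]-[\sigma\overline{\Phi(\mathbf L)}]$$
*with $\mathbf L$ admissible. Then $(\psi_D\xi)|_Y$ is negligible for all large $D$.*

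### 4.1. Concordance of local systems

Let $\rho_0,\rho_1$ be complex local systems on $L$. We call them *concordant* if there are a vector bundle $V$ with connection $\nabla$ on $L\times[0,1]$, and Hermitian metrics $h_t$ on $V$ continuous in $t$, with the following two properties.

1. For some $N\ge1$ and $k\ge0$, the bundle $(V,\nabla)$ equals $\rho_i^{\oplus N}\oplus\mathbb C^k$ near $L\times\{i\}$, $i=0,1$. There $h_t$ is a fixed direct sum metric, standard on $\mathbb C^k$.
2. Measured by $h_t$, we have $|\nabla h_t|=O(\tau)$. The curvature of $\nabla$ is $O(1)$, and its restriction to the slices $L\times\{s\}$ is $O(t)$.

This is an equivalence relation compatible with direct sums. It can be checked on each component of $L$.

**Lemma 4.2.** *Two local systems of the same rank $r$ are concordant if either*

(i) *they lie in one connected component of $\mathrm{Hom}(\pi_1L,GL_r(\mathbb C))$, or*

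(ii) *they have the same class in $[L,BGL(\mathbb C)^+]\otimes\mathbb Q$, where $GL(\mathbb C)$ is discrete.*

*Proof.* For (i), take a smooth path of flat connections and a fixed metric.

For (ii), let $\mathfrak X\subset BGL(\mathbb C)$ be Volodin's space. It is the union of the classifying spaces of the groups of unipotent triangular matrices, over all orderings of the basis. Suslin proved that $\mathfrak X$ is acyclic and that $BGL(\mathbb C)^+\simeq BGL(\mathbb C)\cup\mathrm{Cone}(\mathfrak X)$; see [Su] and [We, IV.1].

After taking multiples, we get a homotopy $L\times[0,1]\to BGL(\mathbb C)\cup\mathrm{Cone}(\mathfrak X)$ between the classifying maps, stationary near the ends. Let $\chi$ be a smooth approximation of the cone coordinate, which is $0$ on $BGL(\mathbb C)$ and $1$ at the apex. On $\{\chi<0.9\}$ we obtain a flat bundle $V$, of finite rank by compactness. On $\{0.1<\chi<0.9\}$ its classifying map lands in $\mathfrak X$.

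The barycentric coordinates of $BGL(\mathbb C)$ give a partition of unity whose members are attached to local flat frames. Over $\mathfrak X$, the frames with nonzero weight at a point differ by unipotent matrices that are triangular for one common ordering. We discard small weights and smooth the others, so that this holds for the closed supports. The weighted average of the frames is then a smooth frame $(e_i)$. Near each point, the connection matrix $(A_{ij})$ in this frame is strictly triangular for some ordering.

Choose smooth functions $g_i$ on $L\times[0,1]$ such that
$$g_i-g_j\ge1\quad\text{on }\operatorname{supp}A_{ij}\cap\{0.2\le\chi\le0.8\}.$$
Locally, constants will do. The condition is convex, so local choices can be patched.

Let $\chi_1$ be a cutoff that rises from $0$ to $1$ as $\chi$ goes from $0.3$ to $0.4$. Let $\chi_2$ fall from $1$ to $0$ as $\chi$ goes from $0.5$ to $0.6$. Extend $V$ and its frame trivially over $\{\chi\ge0.6\}$. On $\{\chi\ge0.2\}$, declare the frame orthogonal and put
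$$\nabla e_j=\chi_2\sum_iA_{ij}e_i,\qquad|e_i|_{h_t}=t^{\chi_1g_i}.$$
Elsewhere keep the flat connection, and extend the metric independently of $t$.

The entries $\chi_2A_{ij}$ have bounded $h_t$-norm, so $|\nabla h_t|=O(\tau)$. The $(i,j)$ entry of the curvature vanishes unless $\chi_1=1$ and $g_i-g_j\ge1$. So the curvature is $O(t)$. ∎

**Lemma 4.3.** *If $\mathbf L$ is admissible and $\sigma\in\mathrm{Aut}(\mathbb C)$, then $\sigma\rho$ and $\sigma\bar\rho$ are concordant.*

*Proof.* Assume that $L$ is connected. A rank one local system deforms to one of finite order, and a finite group is rationally acyclic. By Lemma 4.2, every rank one local system is therefore concordant to the trivial one. This settles case (a).

Let $n=3$ and let $\rho'$ be any local system on $L$. We show that $\rho'$ is concordant to its dual, and that it is concordant to a trivial system if $L$ has zero simplicial volume. This settles case (c). It also settles case (b), where $\sigma\bar\rho\cong(\sigma\rho)^\vee$.

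We may deform $\rho'$ to a point over $\overline{\mathbb Q}$ and add $(\det\rho')^{-1}$. So assume that $\rho'$ takes values in $SL(\overline{\mathbb Q})$. Since $K_2(\overline{\mathbb Q})=0$, the space $BSL(\overline{\mathbb Q})^+$ is $2$-connected. The class of $\rho'$ is therefore determined by
$$\rho'_*[L]\in H_3(SL(\overline{\mathbb Q}))=K_3(\overline{\mathbb Q}).$$

By Borel's theorem [Bo], this element is determined up to torsion by its pairings with the Borel class in $H^3(SL(\mathbb C);\mathbb R)$, taken over all embeddings $\overline{\mathbb Q}\to\mathbb C$. That class comes from the form $\mathrm{tr}(a[b,c])$ on Hermitian matrices, which is invariant under $a\mapsto-a^{\mathsf T}$. So the pairings for $\rho'$ and its dual agree. The Borel class is also bounded [BBI], so the pairings vanish if $L$ has zero simplicial volume. Now apply Lemma 4.2 (ii). ∎

### 4.2. Polygons of small area

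We say that $L$ is in *general position* if it is transverse to all $S_d$, and the maps $x$ and $y-dx$ ($d\in\mathbb Z$) from $L$ to $\mathbb R^n/\mathbb Z^n$ have finite fibers.

A generic Hamiltonian perturbation achieves this. Indeed, a non-isolated point of a fiber is a critical point of infinite Milnor number of a local generating function. Such germs have infinite codimension [To], so jet transversality excludes them. By (F1) we may assume general position from now on.

Fix a metric on $L$, and let $\eta>0$ be small compared with its convexity radius. For nearby points $q,q'$, let $\rho(q',q)$ be parallel transport along the shortest geodesic.

**Lemma 4.4.** *Given $\mathbf L$, $\eta$ and $k$, there is $\varepsilon>0$ with the following property. Consider the module $CF(-,\mathbf L)$ over any finite family of sections $S_d$. Every operation given by at most $k$ basis morphisms between sections has matrix entries*
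$$m_{q'q}\equiv m^\flat_{q'q}\,\rho(q',q)\pmod{T^\varepsilon},$$
*where the $m^\flat_{q'q}\in\Lambda_0$ have real coefficients and vanish unless $\mathrm{dist}(q,q')<\eta$.*

*Proof.* Take $\varepsilon$ below $\mathrm{val}(b)$ and below the least area of a nonconstant polygon with boundary on $L$ alone. By (F2), the bound on $\mathrm{val}(b)$ then survives changes of auxiliary data. We also take $\varepsilon$ so small that the local system is $\rho\otimes\Lambda_0$ modulo $T^\varepsilon$.

Modulo $T^\varepsilon$, the cochain $b$ is not inserted and nothing bubbles off $L$. By (F2), each entry is then a real combination of powers of $T$ times transports along the $L$-sides of polygons of area less than $\varepsilon$. It suffices to show that these sides have diameter less than $\eta$ when $\varepsilon$ is small.

Suppose not. Then there are polygons with areas tending to zero whose $L$-sides contain arcs of diameter $\eta$. Lift them to $\mathbb R^{2n}$ so that these arcs stay in a bounded set. The other sides of each polygon lie on at most $k+1$ planes. Pass to a subsequence along which the arcs converge to a continuum that is not a point. We may also assume that each plane either escapes to infinity or converges to a plane $\{y-dx=\text{const}\}$ or $\{x=\text{const}\}$.

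By general position, the continuum contains a point that lies on no limit plane and is not a double point. A fixed small ball about this point meets the lift of $L$ in one disc and eventually misses all the planes. The monotonicity inequality in this ball bounds the areas from below, which is a contradiction. ∎

### 4.3. From Floer modules to vector bundles

For each $e\ge0$, fix a basis of $H^0(Y,\mathcal O(e))$ consisting of monomials. Valuations and congruences of sections refer to the coefficients in these bases.

A finite list of points $q\in L$ with integers $e_q$ determines a bundle $\bigoplus_q\rho_q\otimes\mathcal O_Y(e_q)$. A matrix $g=(g_{q'q})$ of sections of $\mathcal O_Y(e_{q'}-e_q)$ is *$\eta$-local* if $g_{q'q}=0$ whenever $\mathrm{dist}(q,q')\ge\eta$. It then defines a map $g\otimes\rho=(g_{q'q}\,\rho(q',q))$ between two such bundles.

The phases of the $S_d$ are bounded. So for each $\mathbf L$ there is an integer $a$ such that all complexes $CF(S_d,\mathbf L)$, and the cohomology sheaves of $\Phi(\mathbf L)$, lie in degrees $[-a,a]$. The point of the next lemma is that the precision $R$ is arbitrary while the loss $C$ is fixed.

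**Lemma 4.5.** *There are constants $C\ge1$ and $e$, depending only on $a$, with the following property. Given $\mathbf L$, $R>0$ and $\eta$, for all large $D$ there are bundles $P,P'$ as above and maps $f:P\to P'$ and $H_i:P'\to P(e)$, $0\le i\le26$, such that:*

1. *$fH_if=X_i^e f$. In particular, $\ker f$ is a vector bundle.*
2. *$[\psi_D\Phi(\mathbf L)]|_Y$ equals $\pm[\ker f]$ plus a combination of the classes $[\mathcal O_Y(j)]$.*
3. *Modulo $T^R$ we have $f\equiv f^\flat\otimes\rho$ and $H_i\equiv H_i^\flat\otimes\rho$, with $f^\flat$ and $H_i^\flat$ $\eta$-local. Their coefficients are finite sums of valuation at least $-C$, and $\overline{f^\flat}=f^\flat$.*
4. *$f^\flat H_i^\flat f^\flat\equiv X_i^ef^\flat$ modulo $T^{R-3C}$.*

*Proof.* Put $g=n+4$, $m=g+a+2$ and $\ell=2m$. Let $\Delta\subset\check M\times Y$ be the graph of the inclusion. Choose an exact sequence
$$K_\ell\to\cdots\to K_0\to\mathcal O_\Delta\to0,\qquad K_j=N_{d_j}\boxtimes W_j^\vee,\quad W_j=\mathcal O_Y(e_j)^{\oplus r_j},$$
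with $d_0>\dots>d_\ell$, defined over the series with rational coefficients. Let $K$ be the complex with $K_j$ in degree $-j$. We regard it as a twisted complex over the category $\mathcal A$ of the $S_{d_j}$, with coefficients in bundles on $Y$.

Let $K'\subset K$ consist of the terms with $j\le\ell-g$, and let $K''$ be the quotient consisting of the terms with $j\ge g$. The cohomology sheaves of $K'$ lie at $j=0,\ell-g$, and those of $K''$ lie at $j=g,\ell$. Put $U_i=\{X_i\ne0\}\subset Y$. On $\check M\times U_i$, morphisms $K'\to K''$ are built from groups $\mathrm{Ext}^k$ with $k\in\{g,\ell,2g-\ell\}$. These vanish, since each such $k$ is negative or exceeds the dimension $n+3$.

So the natural map $K'\to K''$ has a null-homotopy $h_i$ as a map of twisted complexes over $\mathcal A\otimes\mathcal O(U_i)$. The data $K$ and $h_i$ are finite and depend only on $a$.

Substitute $T\to T^D$ in $CF(-,\mathbf L)$ and pull it back to $\mathcal A$ by Lemma 2.1. Evaluating this module on $K$ gives a complex of bundles on $Y$ with terms
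$$P^k=\bigoplus_jCF^{k-j}(S_{Dd_j},\mathbf L)\otimes W_j .$$
Let $f:P^m\to P^{m+1}$ be its differential.

In degrees $m-1$, $m$ and $m+1$, only indices $g\le j\le\ell-g$ occur. In these degrees the complexes obtained from $K$, $K'$ and $K''$ coincide, and the natural map induces the identity by unitality. So $h_i$ gives a contraction of $P^\bullet|_{U_i}$ in degree $m$. Composing with $f$ and clearing denominators gives (1).

The components of the differential of $K$ have degree zero. The higher terms of the functors of subsection 2.3 vanish on them, because the outputs would have negative degree. So $P^\bullet$ is obtained by evaluating on $\pi_D^*K$. By adjunction, with $\mathcal E=\psi_D\Phi(\mathbf L)$,
$$P^\bullet\simeq R\mathrm{pr}_{Y*}R\mathcal Hom(K,\mathrm{pr}_{\check M}^*\mathcal E).$$
The kernel $Z$ of $K_\ell\to K_{\ell-1}$ is locally free, and the normal bundle of $\Delta$ is trivial. We obtain a triangle
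$$\mathcal E|_Y[-n]\to P^\bullet\to R\mathrm{pr}_{Y*}(Z^\vee\otimes\mathrm{pr}_{\check M}^*\mathcal E)[-\ell].$$
The first term has cohomology in degrees at most $a+n<m$, and the third in degrees at least $\ell-a>m$. So $\mathcal E|_Y[-n]$ is quasi-isomorphic to $\cdots\to P^{m-1}\to\ker f$. This gives (2).

The maps $f$ and $H_i$ are linear combinations of module operations with at most $2\ell+1$ inputs. The coefficients come from $K$, from $h_i$ and from the functor of Lemma 2.1. That functor is defined over $\Lambda_0$, so the coefficients have valuation at least $-C$, with $C$ depending only on $a$. Those of $f$ are real. Take $\varepsilon$ from Lemma 4.4 and let $D\varepsilon\ge R+C$. Truncating the coefficients at $T^R$ gives (3).

Only sections of bounded degree occur. After enlarging $C$ at the outset, we may assume that expanding a product of up to three of them in our bases lowers the valuation by at most $C$. Since $\rho$ is flat and $\eta$ is small, twisting by $\rho$ preserves these products. So (4) follows from (1) and (3). ∎

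### 4.4. Proof of Proposition 4.1

**Choice of constants.** Choose one $a$ for all the branes involved, and take $C$ from Lemma 4.5. Put $c=4C$ and $R=17c$.

For each brane, Lemma 4.3 gives a concordance $(V,\nabla)$ from $\rho_0=\sigma\rho$ to $\rho_1=\sigma\bar\rho$. We use the metrics $h_{t^R}$, for which the slices $V_s=V|_{L\times\{s\}}$ have curvature $O(t^R)$. Transport along a path of length $l$ has norm at most $t^{-c_0l}$, with $c_0$ fixed. So we can choose $\eta$ such that:

- transport along a geodesic of length at most $3\eta$ is $O(t^{-1})$, and so is its covariant derivative in $s$;
- transport in $V_s$ along three consecutive geodesics of length less than $\eta$ differs by $O(t^{R-1})$ from transport along the geodesic joining the endpoints.

Now take $D$ so large that Lemma 4.5 applies to every brane. Put $f_0=\sigma f$ and $f_1=\sigma\bar f$, and rename $\sigma f^\flat,\sigma H_i^\flat$ as $f^\flat,H_i^\flat$. Because the original $f^\flat$ was real, the two maps have the same scalar part:
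$$f_0\equiv f^\flat\otimes\rho_0,\qquad f_1\equiv f^\flat\otimes\rho_1\pmod{T^R}.\tag{4.1}$$
By Lemma 4.5 (2), $(\psi_D\xi)|_Y$ is an integer combination of the classes $[\ker f_0]-[\ker f_1]$ in $K_0(Y)$.

**Passage to convergent series.** This identity already holds over a finitely generated $\mathbb F$-subalgebra of $\Lambda$. We may assume that this algebra contains the coefficients of $f_0$, $f_1$ and their homotopies $\sigma H_i$, $\sigma\bar H_i$.

Algebraically closed nontrivially valued fields are model complete [Ro]. Thus a finite system of polynomial equations and valuation inequalities over $\mathbb F$ that is solvable in $\Lambda$ is solvable in $\mathbb F$. So the subalgebra has an $\mathbb F$-point which changes each of these coefficients by a term of valuation at least $R$.

By Lemma 4.5 (1), the kernels are locally kernels of idempotents, so they commute with this specialization. We may therefore assume that all the data, and the identity in $K_0$, are defined over $\mathbb F$. It remains to show, for one brane, that $[\ker f_0]-[\ker f_1]$ is negligible.

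**A path of subbundles.** Set $T=t$. On $Y_t\times[0,1]$ consider the bundles $\bigoplus_qV_{(q,s)}\otimes\mathcal O(e_q)$. Give them the metric obtained from $h_{t^R}$ and the Fubini–Study metric. Use the Chern connection along $Y_t$, and the unitary part of $\nabla$ along $s$.

Let $F_s=f^\flat\otimes V_s$, defined by transport in $V_s$ along shortest geodesics. By (4.1), we can correct $F_s$ near the ends by a term $O(t^R)$, holomorphic on $Y_t$, so that
$$F_i=f_i^{\oplus N}\oplus(f^\flat)^{\oplus k}\qquad(i=0,1).$$
At a point of $Y_t$ where $|X_j|$ is the largest coordinate, put $H=X_j^{-e}H_j^\flat\otimes V_s$. Lemma 4.5 (3), (4) and the choice of $\eta$ give, uniformly on $Y_t\times[0,1]$,
$$|F|,\ |\nabla F|,\ |H|=O(t^{-c}),\qquad|FHF-F|=O(t^{R-c}).$$
The ranks of the bundles affect the implied constants, but not the exponents.

Pair the last estimate with singular vectors of $F$. Every singular value $\mu$ then satisfies
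$$\mu\le\mu^2|H|+O(t^{R-c}).$$
So $\mu$ is either *small*, meaning $O(t^{R-c})$, or *large*, meaning at least a constant times $t^c$. The orthogonal projection $\Pi$ onto the small singular vectors is therefore smooth, and continuous in $t$. Its image is a vector bundle $\mathcal V$ on $Y_t\times[0,1]$ with unitary connection $\Pi\nabla$.

The exact identity of Lemma 4.5 (1) shows that the nonzero singular values of $f_0$ and $f_1$ are large. Hence
$$\mathcal V|_{s=i}=(\ker f_i)^{\oplus N}\oplus\mathcal V' .$$
Here $\ker f_i$ carries its Chern connection, and $\mathcal V'$ is the same bundle with connection at both ends.

**The curvature estimate.** The diagonal blocks of $\nabla\Pi$ vanish. Let $u,u'$ be unit eigenvectors of $F^*F$, for a small singular value $\mu$ and a large one $\mu'$ respectively. Then
$$\langle(\nabla\Pi)u,u'\rangle=\frac{\langle\nabla(F^*F)u,u'\rangle}{\mu^2-\mu'^2}.$$
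This gives $|\nabla\Pi|=O(t^{-4c})$. Since $F$ is holomorphic along $Y_t$, we have $\bar\partial(F^*F)u=(\bar\partial F^*)Fu=O(t^{R-2c})$. Therefore
$$|(\bar\partial\Pi)\Pi|=O(t^{R-4c}).$$

The curvature $\Theta$ of $\mathcal V$ is $\Pi\,\nabla\Pi\wedge\nabla\Pi\,\Pi$ plus a form of type $(1,1)$ on $Y_t$. It follows that
$$|\Theta^{0,2}|=O(t^{R-8c}),\qquad|\Theta(\partial_s,\cdot)|=O(t^{-8c}).\tag{4.2}$$

**Transgression.** Consider the Cheeger–Simons character refining $c_1^2-2c_2$. It is additive, and its variation along a path of connections is the fiber integral of its Chern–Weil form [CS]. For the Chern connection of a holomorphic bundle it induces the Chern class in Deligne cohomology [GS, Br]. The contributions of $\mathcal V'$ at the two ends cancel.

So $2N\,ch_2([\ker f_0]-[\ker f_1])$ is homologically trivial, and
$$\nu_t(\phi)=\pm\frac1{4\pi^2}\int_{Y_t\times[0,1]}\mathrm{tr}(\Theta\wedge\Theta)\wedge\phi$$
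is a continuous lift of its Abel–Jacobi invariant.

For $\phi=\Omega$, only the product of the two components in (4.2) contributes. The Fubini–Study volume of $Y_t$ is constant, and $\|\Omega\|_{L^2}=O(\tau^{3/2})$. Hence
$$|\nu_t(\Omega)|=O(t^{R-16c}\,\tau^{3/2})\to0 .$$
This completes the proof of Proposition 4.1. ∎

## 5. Homological mirror symmetry of $T^{2n}$ without idempotent completion

For $\lambda\in\mathcal R$, let $\mathcal G_\lambda$ be the pull-back of $\varphi_{\lambda*}\mathcal O_{C_\lambda}$ under the projection $\check M\to E^3$. For each odd prime $p$, fix $\lambda_p\in\mathcal R$ whose $\zeta$ has order $p$.

**Theorem 5.1.** *Let $n\ge3$. The classes $[\mathcal G_{\lambda_p}]$ are linearly independent in the cokernel of*
$$\Phi:K_0(\mathit{Tr}(Fuk(M)))\to K_0(\check M).$$
*In particular, this cokernel has infinite rank.*

**Corollary 5.2.** *Let $\mathcal C$ be $Fuk(M)$, or any full subcategory containing the sections $S_d$. Then $\mathit{Tr}(\mathcal C)$ is not idempotent complete and has no bounded t-structure. Hence it carries no Bridgeland stability condition, and it is not equivalent to the bounded derived category of any abelian category.*

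*Proof.* The sheaf $\mathcal G_{\lambda_3}$ is a summand of $\Phi(X)$ for a twisted complex $X$ of sections. The corresponding idempotent comes from one of $X$, which cannot split by Theorem 5.1. A triangulated category with a bounded t-structure is idempotent complete [LC]. ∎

The group $K_0(\check M)$ is generated by vector bundles. It is also generated by the stable objects of any locally finite stability condition. This gives the following.

**Corollary 5.3.** *Some vector bundle on $\check M$ is not mirror to any admissible brane, in particular to any Lagrangian multi-section with a rank one local system, nor to any twisted complex of admissible branes. For every locally finite stability condition on $D^b(coh(\check M))$, some stable object has the same property.* ∎

The rest of this section is devoted to the proof of Theorem 5.1. An automorphism $\sigma\in\mathrm{Aut}(\mathbb C/\mathbb Q^{ab})$ fixes $\zeta$. So $\sigma\lambda=\lambda^{\chi_\lambda(\sigma)}$ for a character $\chi_\lambda$ with values $\pm1$.

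**Lemma 5.4.** *If $p_\lambda\ne p_{\lambda'}$, then $\chi_\lambda\ne\chi_{\lambda'}$.*

*Proof.* Let $p>p'$ be the orders of $\zeta$ and $\zeta'$. The equation of $\lambda$ has discriminant $\zeta(\zeta-4)$, so $\mathbb Q^{ab}(\lambda)=\mathbb Q^{ab}(\sqrt{4-\zeta})$.

Suppose that the characters agree. Then $\gamma=(4-\zeta)(4-\zeta')$ has a square root in an abelian extension of $\mathbb Q$. It follows that $g(\gamma)/\gamma$ is a square in $\mathbb Q(\zeta,\zeta')$ for every automorphism $g$ of that field. So the valuations of $\gamma$ at the primes over any rational prime $l$ all have the same parity.

As $2^p-1\equiv3\pmod4$, some prime $l$ divides $2^p-1$ to an odd power. We have $l\equiv1\pmod p$, and $4$ has order $p$ modulo $l$. The norm $(2^p-1)(2^p+1)/3$ of $4-\zeta$ has odd valuation at $l$. The prime $l$ splits completely in $\mathbb Q(\zeta)$, and $\zeta\equiv4$ at exactly one of the $p-1$ primes over it. So $4-\zeta$ has odd valuation at that prime and is a unit at the others.

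Finally, $l$ is unramified in $\mathbb Q(\zeta,\zeta')$, and $4-\zeta'$ is a unit over $l$ because $p'\ne p$. Both parities therefore occur for $\gamma$, which is a contradiction. ∎

*Proof of Theorem 5.1.* Suppose that $\sum n_p[\mathcal G_{\lambda_p}]$ is an integer combination of classes $[\Phi(\mathbf L)]$. Let $\sigma\in\mathrm{Aut}(\mathbb C/\mathbb Q^{ab})$. By (3.2), the class
$$\xi=\sum_pn_p\bigl([\mathcal G_{\sigma\lambda_p}]-[\mathcal G_{\sigma\bar\lambda_p}]\bigr)$$
is defined over $\mathbb F$ and satisfies the hypothesis of Proposition 4.1. So $(\psi_D\xi)|_Y$ is negligible for some $D$.

Let $Z$ be the corresponding combination of the curves $\varphi_{\lambda*}[C_\lambda]$. On $Y_t$ we have
$$ch_2((\psi_D\xi)|_Y)=D^{n-3}\,\pi_{D*}Z_{t^D},$$
where $\pi_D:Y_{t^D}\to Y_t$ is again given by $z\mapsto z$. This isogeny is injective on homology, so $Z$ is homologically trivial. Push forward the chains $\Gamma_{t^D}$ of Lemma 3.1. We have $\pi_D^*\Omega=\Omega$, and replacing $\tau$ by $D\tau$ does not change a constant term. So subsection 3.1 and Lemma 3.1 give
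$$\sum_pn_p\,p^3\bigl(v(\sigma\lambda_p)-v(\sigma\bar\lambda_p)\bigr)=0 .$$
This holds for every $\sigma$. By (3.5), it says that
$$\sum_pn_p\,p^3\,v(\lambda_p)\,(\chi_{\lambda_p}+\chi_{\bar\lambda_p})=0 .$$
Distinct characters are linearly independent, and $v(\lambda_p)\ne0$. By Lemma 5.4, every $n_p$ vanishes. ∎

**Remark 5.5.** There is no such obstruction for $n\le2$. In that case $K_0(E^n)$ is generated by line bundles and points, which are mirror to linear tori with rank one local systems.

**Remark 5.6.** Let $n=3$ and allow all local systems. By Theorem 5.1, a twisted complex mirror to $\mathcal G_{\lambda_p}$ must contain a Lagrangian that has a hyperbolic piece and carries a non-unitary local system. This agrees with the role expected for hyperbolic Lagrangians in the quintic; see [Ha]. We do not know whether such a twisted complex exists.
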